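\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\pow}{\mathscr{P}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\sm}{\setminus}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Prob}{\mathrm{Prob}}
\DeclareMathOperator{\cov}{cov}
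\DeclareMathOperator{\dist}{dist}

\title{A rigid quotient over an analytic P-ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in $\ZFC$, an analytic P-ideal $\I$ on $\NN$ such that the Boolean algebra $\pow(\NN)/\I$ has no automorphism other than the identity. This refutes the conjecture that the Continuum Hypothesis provides every quotient of $\pow(\NN)$ over a Borel ideal with a nontrivial automorphism. As a corollary, and with no appeal to forcing axioms, every isomorphism between reduced products of UHF algebras over $\I$ fixes the center, and every automorphism of the reduced power of a finite-dimensional C*-algebra over $\I$ acts coordinatewise.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

By an \emph{ideal} on a countably infinite set we mean a proper ideal of subsets which contains all finite sets. An ideal $\I$ on $\NN$ is \emph{Borel}, or \emph{analytic}, if it is so as a subset of the Cantor space $\pow(\NN)$. It is a \emph{P-ideal} if for every sequence $X_j\in\I$ there is $X\in\I$ such that each $X_j\sm X$ is finite. Given unital C*-algebras $\A_n$, let $\bigoplus_\I\A_n$ consist of the bounded sequences $(x_n)$ such that $\{n : \|x_n\|>\varepsilon\}\in\I$ for all $\varepsilon>0$. The corona of this algebra is the \emph{reduced product}
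\[
  \prod \A_n \Big/ \bigoplus\nolimits_\I \A_n .
\]
When every $\A_n$ is $\CC$ we write it as $\ell^\infty/c_\I$; its projections form the Boolean algebra $\pow(\NN)/\I$.

The automorphisms of such quotients usually depend on the axioms of set theory. For the ideal $\Fin$ of finite sets, the Continuum Hypothesis ($\CH$) gives $2^{2^{\aleph_0}}$ automorphisms of $\pow(\NN)/\Fin$ (\cite{Rudin}). Under Todor\v cevi\'c's Axiom and Martin's Axiom, each automorphism comes from a bijection between cofinite sets (\cite{Velickovic}). Coskey and Farah~\cite{Coskey-Farah} conjectured a similar dichotomy for the coronas of separable C*-algebras. Its forcing-axiom half was proved by McKenney~\cite{McKenney} for reduced products of UHF algebras over $\Fin$, and by Vignati~\cite{Vignati} in general. Our subject is the dichotomy which arises when one varies the ideal. Call an isomorphism $\pow(\NN)/\I\to\pow(\NN)/\J$ \emph{topologically trivial} if it is induced by a Borel map $\pow(\NN)\to\pow(\NN)$. The following are the two parts of Conjecture~3.1 in the survey of Farah, Ghasemi, Vaccaro and Vignati~\cite{FGVV}; in both, $\I$ and $\J$ are Borel ideals.

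\begin{conj}
\label{conj.CH}
Under $\CH$, if $\pow(\NN)/\I$ and $\pow(\NN)/\J$ are isomorphic, then some isomorphism between them is not topologically trivial.
\end{conj}

\begin{conj}
\label{conj.FA}
Under forcing axioms, every isomorphism between $\pow(\NN)/\I$ and $\pow(\NN)/\J$ is topologically trivial.
\end{conj}

For analytic P-ideals, Conjecture~\ref{conj.FA} is a theorem of Farah~\cite{Farah.AQ}; see also~\cite{Farah.Biba}. The evidence for Conjecture~\ref{conj.CH} comes from saturation. Just and Krawczyk~\cite{Just-Krawczyk} showed that quotients over $F_\sigma$ ideals are countably saturated, and Farah~\cite{Farah.HM} extended this to a class of ideals of arbitrarily high Borel complexity. Quotients over density ideals and their generalizations are countably saturated as metric structures (see~\cite{Farah-Shelah.RCQ}). In all of these cases $\CH$ yields $2^{2^{\aleph_0}}$ automorphisms, by a back-and-forth argument. Farah and Shelah point out in~\cite[\S1]{Farah-Shelah.TA} that it is unclear what happens without saturation.

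We show that Conjecture~\ref{conj.CH} fails as badly as it can, and that it fails among the analytic P-ideals. For an element $a$ of a Boolean algebra $\BB$, write $\BB\rs a$ for the algebra of elements below $a$. A homomorphism is \emph{$\sigma$-continuous} if it takes decreasing sequences with infimum $0$ to sequences with infimum $0$.

\begin{thm}
\label{main.rigid}
There is an $F_{\sigma\delta}$ P-ideal $\I$ on $\NN$ such that the only automorphism of $\BB=\pow(\NN)/\I$ is the identity. Moreover,
\begin{enumerate}
  \item\label{main.relative} if $\BB\rs a$ and $\BB\rs b$ are isomorphic then $a=b$, and
  \item\label{main.embedding} the only $\sigma$-continuous embedding of $\BB$ into itself is the identity.
\end{enumerate}
\end{thm}

This is a theorem of $\ZFC$, so in particular it holds under $\CH$. By the result of Just and Krawczyk, $F_{\sigma\delta}$ cannot be replaced by $F_\sigma$. Rigid Boolean algebras go back at least to Kat\v etov~\cite{Katetov}; the point here is that the ideal is Borel. The closest earlier result we know of is due to Oliver~\cite{Oliver}, who found continuum many analytic P-ideals whose quotients are pairwise nonisomorphic in $\ZFC$. Part~\eqref{main.relative} gives a new proof of this, in which all of the relative algebras of a single quotient are told apart.

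The proof attaches invariants to the elements of $\BB$. In Section~\ref{sec:preliminaries} we fix integers $w_i<F_i$ ($i\in\NN$) and pairwise almost disjoint infinite sets $a_t\subseteq\NN$ ($t\in2^\NN$).

\begin{defn}
\label{def.signature}
Let $b$ be an element of a Boolean algebra and let $t\in 2^\NN$. A \emph{$t$-signature} on $b$ is a family of elements $b(i,u)\le b$ ($i\in a_t$, $u<F_i$) such that
\begin{enumerate}
  \item[(S1)] $\bigvee_{u\in U}b(i,u)=b$ whenever $i\in a_t$ and $U\subseteq F_i$ has $w_i+1$ elements;
  \item[(S2)] for every choice of $u_i<F_i$ ($i\in a_t$) there is a sequence $c_0\ge c_1\ge\cdots$ with infimum $0$ such that $b(i,u_i)\le c_i$ for all $i\in a_t$.
\end{enumerate}
\end{defn}

The even digits of a point $t\in2^\NN$ will code a subset $Z(t)$ of the set which carries $\I$, and we regard $t$ as a name for $Z(t)$. Write $[X]$ for the class of a set $X$ in $\BB$. Theorem~\ref{main.rigid} follows from two properties of our ideal. The first is that every nonzero element is signed, somewhere, with one of its names.

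\begin{thm}
\label{main.existence}
If $X\notin\I$, then there is $t\in2^\NN$ with $Z(t)=X$ such that some nonzero $b\le[X]$ carries a $t$-signature.
\end{thm}

The second is that a signature can only appear below the set which it names.

\begin{thm}
\label{main.location}
If $b\in\BB$ carries a $t$-signature, then $b\le[Z(t)]$.
\end{thm}

The analysis of reduced products in~\cite{McKenney} begins by using forcing axioms to control the center. Over our ideal no axiom is needed for this. All UHF algebras below are separable and unital, and full matrix algebras are included.

\begin{cor}
\label{main.cor}
Let $\I$ be the ideal of Theorem~\ref{main.rigid}.
\begin{enumerate}
  \item\label{cor.uhf} If $\A_n$ and $\B_n$ are UHF algebras, then every isomorphism
  \[
    \prod\A_n\Big/\bigoplus\nolimits_\I\A_n\longrightarrow\prod\B_n\Big/\bigoplus\nolimits_\I\B_n
  \]
  is the identity on the common center $\ell^\infty/c_\I$. If the $\A_n$ and $\B_n$ fall into finitely many isomorphism classes, then such an isomorphism exists if and only if $\{n:\A_n\not\simeq\B_n\}\in\I$.
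  \item\label{cor.fd} If $\A$ is a finite-dimensional C*-algebra, then every automorphism of $\prod\A/\bigoplus_\I\A$ is induced by a sequence of automorphisms of $\A$.
\end{enumerate}
\end{cor}

The algebras $\bigoplus_\I\A_n$ are not separable, so these coronas lie outside the scope of the conjectures of~\cite{Coskey-Farah}.

Some ingredients of the construction are borrowed. The covering numbers of Section~\ref{subsec:norms} are of the kind used to build pathological submeasures (\cite{Herer-Christensen}, \cite{Talagrand}). Logarithmic norms at widely separated scales, and the way we prune trees in Section~\ref{sec:location}, come from creature forcing; see~\cite{Goldstern-Shelah}. Letting a sequence of scales code another object recalls the coding of Maurey and Rosenthal~\cite{Maurey-Rosenthal}.

Section~\ref{sec:preliminaries} sets up the finite combinatorics and derives Theorem~\ref{main.rigid} and Corollary~\ref{main.cor} from Theorems~\ref{main.existence} and~\ref{main.location}. We define the ideal in Section~\ref{sec:ideal}, and prove the latter two theorems in Sections~\ref{sec:existence} and~\ref{sec:location} respectively.

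\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Set theory}
\label{subsec:set-theory}

A natural number is identified with the set of its predecessors, and $[F]^w$ is the set of $w$-element subsets of $F$. We write $\{0,1\}^n$ for the set of binary strings of length $n$, and $s\subseteq t$ when $s$ is an initial segment of $t$. Enumerate the finite binary strings, without repetitions and in order of nondecreasing length, as $\sigma_0,\sigma_1,\ldots$. Then $\sigma_i$ has length at most $i$. For $t\in2^\NN$ put
\[
  a_t=\{i:\sigma_i\subseteq t\}.
\]
These sets are infinite, and $a_t\cap a_{t'}$ is finite when $t\ne t'$.

Let $\Prob$ be the space of Borel probability measures on $2^\NN$ with the weak* topology. It is compact and metrizable, and $\lambda\mapsto\lambda(E)$ is continuous for every clopen set $E$. We need one result from descriptive set theory, a consequence of the Jankov--von Neumann theorem.

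\begin{fact}[{\cite[Theorems~18.1 and~21.10]{Kechris}}]
\label{fact.JvN}
Let $S$ and $T$ be Polish spaces, let $\nu$ be a Borel probability measure on $S$, and let $C\subseteq S\times T$ be a Borel set which projects onto $S$. Then $C$ contains the graph of a $\nu$-measurable function $S\to T$.
\end{fact}

\subsection{Norms and signatures}
\label{subsec:norms}

Starting from $F_{-1}=1$, define by recursion on $i\in\NN$
\begin{gather*}
  Q_i=2^{F_{i-1}},\qquad w_i=Q_i^{2^i},\qquad M_i=\prod_{j<i}|K_j|,\\
  F_i=(i+2)\,w_i\,M_i^{\,i},\qquad K_i=[F_i]^{w_i}.
\end{gather*}
Note that $F_i>w_i\ge Q_i>F_{i-1}$. For $u<F_i$ let
\[
  G_{i,u}=\{v\in K_i: u\notin v\}.
\]
Each point of $K_i$ lies outside exactly $w_i$ of these sets. For $S\subseteq K_i$, let $\cov(S)$ be the least number of sets $G_{i,u}$ needed to cover $S$. Then $\cov(K_i)=w_i+1$. Define the \emph{norm} $\rho_i$ by $\rho_i(\emptyset)=0$ and
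\[
  \rho_i(S)=2^{-i}\bigl(1+\log_{Q_i}\cov(S)\bigr)\qquad(S\ne\emptyset).
\]

\begin{lemma}
\label{norms}
The function $\rho_i$ is monotone and subadditive, $\rho_i(K_i)>1$, and $\rho_i(G_{i,u})=2^{-i}$. If a nonempty set $S\subseteq K_i$ is divided into at most $Q_i$ pieces, then some piece has norm at least $\rho_i(S)/2$.
\end{lemma}

\begin{proof}
Monotonicity and the two values are clear. Every nonempty set has norm at least $2^{-i}$. If $S\neq\emptyset$ is the union of at most $Q_i$ sets, then one of them, say $S'$, has $\cov(S')\ge\cov(S)/Q_i$. So $S'\ne\emptyset$ and
\[
  \rho_i(S)\le\rho_i(S')+2^{-i}\le2\rho_i(S').
\]
The first of these inequalities, applied to a union of two nonempty sets, also gives subadditivity.
\end{proof}

Definition~\ref{def.signature} is now complete, and we can reduce the main theorem to the two statements about signatures.

\begin{proof}[Proof of Theorem~\ref{main.rigid}]
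Let $\I$ be the ideal defined in Section~\ref{sec:ideal}. It is an $F_{\sigma\delta}$ P-ideal by Proposition~\ref{p-ideal}. Let $\Phi:\BB\rs a\to\BB\rs b$ be a $\sigma$-continuous embedding. We show that
\begin{equation}
\label{eq.expanding}
  c\le\Phi(c)\qquad\text{for all }c\le a.
\end{equation}
Otherwise $c\sm\Phi(c)=[X]$ for some $X\notin\I$. By Theorem~\ref{main.existence} there are $t$ with $Z(t)=X$ and a nonzero $d\le[X]$ which carries a $t$-signature. The sequences in (S2) may be taken below $d$, so $\Phi$ maps this signature to a $t$-signature on $\Phi(d)$. By Theorem~\ref{main.location}, $\Phi(d)\le[X]$. But $\Phi(d)\le\Phi(c)$, which is disjoint from $[X]$. Hence $\Phi(d)=0$, contradicting injectivity.

Isomorphisms are $\sigma$-continuous, so part~\eqref{main.relative} follows on applying~\eqref{eq.expanding} to an isomorphism and to its inverse. When $a=b=1$, applying~\eqref{eq.expanding} to $c$ and to its complement gives $\Phi(c)=c$. This proves part~\eqref{main.embedding}, and with it rigidity.
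\end{proof}

\subsection{Reduced products}
\label{subsec:reduced}

Let $\Sigma\subseteq\beta\NN$ be the closed set of ultrafilters disjoint from $\I$. This is the Stone space of $\BB$, and $\ell^\infty/c_\I=C(\Sigma)$. Theorem~\ref{main.rigid} says that every homeomorphism between clopen subsets of $\Sigma$ is an identity map.

\begin{proof}[Proof of Corollary~\ref{main.cor}]
\eqref{cor.uhf} The center is computed as in~\cite{McKenney}. If $x$ is an element of a UHF algebra, then averaging over the unitary groups of matrix subalgebras shows that $\dist(x,\CC1)\le\sup_u\|ux-xu\|$, with $u$ ranging over the unitaries. So given $(x_n)\in\prod\A_n$ there are unitaries $u_n$ with $\|u_nx_n-x_nu_n\|\ge\dist(x_n,\CC1)/2$. It follows that the center of each reduced product is $C(\Sigma)$. An isomorphism restricts to an automorphism of $C(\Sigma)$, which must be the identity.

Let $S_d$ be the set of $n$ such that $M_d(\CC)$ embeds unitally into $\A_n$, and define $S_d'$ likewise from $\B_n$. Approximate matrix units can be perturbed to exact ones (\cite{Glimm}). Hence, for $X\notin\I$, the corner of the first reduced product cut out by the central projection $[X]$ contains a unital copy of $M_d(\CC)$ exactly when $[X]\le[S_d]$. If the reduced products are isomorphic, we therefore have $[S_d]=[S_d']$ for every $d$. By Glimm's classification~\cite{Glimm}, finitely many isomorphism classes of UHF algebras are distinguished by finitely many values of $d$. So in this case $\{n:\A_n\not\simeq\B_n\}\in\I$. The converse is clear.

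\eqref{cor.fd} The reduced power is $C(\Sigma,\A)$, and its center is $C(\Sigma\times m)$, where $m$ is the number of simple summands of $\A$. An automorphism induces a homeomorphism of $\Sigma\times m$. This splits into finitely many homeomorphisms between clopen subsets of $\Sigma$, and so it preserves the first coordinate. The automorphism thus fixes $C(\Sigma)$ pointwise, and is given by a continuous map $\Sigma\to\operatorname{Aut}(\A)$. Since $\operatorname{Aut}(\A)$ is a compact Lie group, and hence an absolute neighborhood retract, this map extends continuously to a clopen neighborhood of $\Sigma$ in $\beta\NN$. Extend it by the identity automorphism to the rest of $\beta\NN$. Its restriction to $\NN$ is the required sequence.
\end{proof}

\section{The ideal}
\label{sec:ideal}

For $n\ge1$, let $h(n)$ be the largest $h$ with $M_h\le n$, and put
\[
  H_n=\prod_{i<h(n)}K_i .
\]
Then $|H_n|\le n$, $h(n)\le n$ and $h(n)\to\infty$. Fix a set $L_n\supseteq H_n$ with $n^2$ elements, and let $\Omega_n$ be the set of all functions $\{0,1\}^n\to L_n$. The ideal will live on the disjoint union
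\[
  \Omega=\bigsqcup_{n\ge1}\Omega_n,
\]
which we identify with $\NN$ through a fixed bijection $e:\NN\to\Omega$. For $t\in2^\NN$ let
\[
  Z(t)=\{e(m): t(2m)=1\}.
\]
For a binary string $s$ and a finite set $W\subseteq\Omega$, let
\[
  E(s,W)=\{t\in2^\NN : s\subseteq t\text{ and }Z(t)\cap W\ne\emptyset\}.
\]
This set is clopen, and it shrinks when $W$ does.

Let $k\ge0$. We view a member of $H_n^k$ as a sequence indexed by the \emph{positions} $(l,i)$, where $1\le l\le k$ and $i<h(n)$, taken in lexicographic order. The entry at position $(l,i)$ belongs to $K_i$. A \emph{tree} is a nonempty set $P\subseteq H_n^k$. Its \emph{nodes} are the initial segments of its members, and its \emph{root} is the empty sequence. If $\eta$ is a node and $(l,i)$ is the first position after $\eta$, then
\[
  \{v\in K_i:\eta\cat v\text{ is a node of }P\}
\]
is the \emph{successor set} of $\eta$, and we say that it is \emph{at position $(l,i)$}. To \emph{prune} $P$ is to choose a nonempty subset of the successor set of each node outside $P$, and to keep those members of $P$ which always pass through the chosen subsets. The result is a tree, and its successor sets are among the chosen subsets.

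Given distinct strings $\vec s=(s_1,\ldots,s_k)$ in $\{0,1\}^n$ and $p=(p_1,\ldots,p_k)\in H_n^k$, let $\mu_{\vec s,p}$ be the uniform probability measure on
\[
  \{x\in\Omega_n: x(s_l)=p_l\text{ for }1\le l\le k\}.
\]

\begin{defn}
\label{def.probe}
Let $\lambda\in\Prob$ and let $r\ge1$ be an integer. A \emph{$(\lambda,r)$-probe at level $n$} is a triple $(\vec s,P,W)$ such that
\begin{enumerate}
  \item[(P1)] $\vec s=(s_1,\ldots,s_k)$ consists of distinct strings of length $n$, where $0\le k\le r$, and $P\subseteq H_n^k$ is a tree;
  \item[(P2)] $W\subseteq\Omega_n$, and $\mu_{\vec s,p}(W)\ge1/r$ for every $p\in P$;
  \item[(P3)] if $S$ is a successor set of $P$ at a position $(l,i)$ with $\sigma_i\subseteq s_l$, then
  \[
    \rho_i(S)>\frac{\lambda(E(s_l,W))}{r}.
  \]
\end{enumerate}
The probe is \emph{in} a set $X\subseteq\Omega$ if $W\subseteq X$. We say that $X$ is \emph{$r$-small via $\lambda$} if there are $(\lambda,r)$-probes in $X$ at only finitely many levels, and that $X$ is \emph{$r$-small} if this holds for some $\lambda\in\Prob$. Finally,
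\[
  \I=\{X\subseteq\Omega: X\text{ is $r$-small for every }r\}.
\]
\end{defn}

One may think of $\lambda$ as a budget. Mass placed on a name $t$ enforces the norms $\rho_i$, for $i\in a_t$, on the coordinates $t\rs n$, but only for probes which meet $Z(t)$. Since the budget is finite, the names near $t$ cannot enforce these norms in place of $t$ itself.

A $(\lambda,r)$-probe is a $(\lambda,r')$-probe for all $r'\ge r$, so an $r'$-small set is $r$-small. Subsets of $r$-small sets are $r$-small, and so are finite sets.

\begin{lemma}
\label{unions}
If $X_0$ and $X_1$ are $4r$-small, then $X_0\cup X_1$ is $r$-small.
\end{lemma}

\begin{proof}
Let $X_c$ be $4r$-small via $\lambda_c$, for $c<2$, and let $\lambda=(\lambda_0+\lambda_1)/2$. Suppose that $(\vec s,P,W)$ is a $(\lambda,r)$-probe in $X_0\cup X_1$. Give each $p\in P$ a color $c<2$ such that $\mu_{\vec s,p}(W\cap X_c)\ge1/(2r)$. Working towards the root, divide the successor set of each node by color, choose a class of largest norm, and give the node the color of that class. By subadditivity, the chosen class has at least half the norm of the successor set.

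Let $P'$ be the pruned tree and $c$ the color of the root. Every member of $P'$ has color $c$, and $\lambda\ge\lambda_c/2$. Hence $(\vec s,P',W\cap X_c)$ is a $(\lambda_c,4r)$-probe in $X_c$. This can happen at only finitely many levels.
\end{proof}

\begin{prop}
\label{p-ideal}
$\I$ is an $F_{\sigma\delta}$ P-ideal.
\end{prop}

\begin{proof}
By Lemma~\ref{unions}, $\I$ is closed under finite unions. The probes with $k=0$ and $W=\Omega_n$ show that $\Omega$ is not $1$-small. So $\I$ is an ideal.

The inequality in (P3) is strict and the sets $E(s,W)$ are clopen. Hence, for fixed $r$ and $m$, the pairs $(X,\lambda)$ such that there is no $(\lambda,r)$-probe in $X$ at any level $n\ge m$ form a closed subset of the compact space $\pow(\Omega)\times\Prob$. The projection of this set to $\pow(\Omega)$ is closed. It follows that the $r$-small sets form an $F_\sigma$ family, and that $\I$ is $F_{\sigma\delta}$.

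Now let $X_1\subseteq X_2\subseteq\cdots$ be members of $\I$. Choose $\lambda_j\in\Prob$ and $n_1<n_2<\cdots$ such that there is no $(\lambda_j,4^j)$-probe in $X_j$ at any level $n\ge n_j$. Put
\[
  \lambda=\sum_{j\ge1}2^{-j}\lambda_j,\qquad X=\bigcup_{j\ge1}\ \bigcup_{n_j\le n<n_{j+1}}X_j\cap\Omega_n .
\]
Each $X_j\sm X$ is finite. When $2^j\ge r$, every $(\lambda,r)$-probe is a $(\lambda_j,4^j)$-probe. So $X$ is $r$-small via $\lambda$ for every $r$.
\end{proof}

From now on $\BB=\pow(\Omega)/\I$. The next lemma ties smallness to the order structure of $\BB$. It is a form of the familiar fact that the order of a quotient over an analytic P-ideal determines its metric topology (compare~\cite{Farah.HM}).

\begin{lemma}
\label{infima}
Let $X_0\supseteq X_1\supseteq\cdots$ be subsets of $\Omega$. The sequence $[X_j]$ has infimum $0$ in $\BB$ if and only if for every $r$ some $X_j$ is $r$-small.
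\end{lemma}

\begin{proof}
Assume the second condition, and let $[Y]$ be a lower bound. Given $r$, choose $j$ such that $X_j$ is $4r$-small. Since $Y\sm X_j\in\I$, Lemma~\ref{unions} shows that $Y$ is $r$-small. Thus $Y\in\I$.

Conversely, suppose that no $X_j$ is $r$-small. Let $U_{j,n}$ be the set of $\lambda$ for which there is a $(\lambda,r)$-probe in $X_j$ at level $n$. For each $j$, the sets $U_{j,n}$ with $n>j$ form an open cover of $\Prob$. Let $N_j\subseteq(j,\infty)$ index a finite subcover, and put
\[
  Y=\bigcup_j\bigcup_{n\in N_j}X_j\cap\Omega_n .
\]
For every $\lambda$ there are $(\lambda,r)$-probes in $Y$ at infinitely many levels, so $Y\notin\I$. Each $Y\sm X_j$ is finite, so $[Y]$ is a nonzero lower bound.
\end{proof}

\section{Existence of signatures}
\label{sec:existence}

This section proves Theorem~\ref{main.existence}. The $t$-signature will be written on the set
\[
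  R_t=Z(t)\cap\bigcup_{n\ge1}\{x\in\Omega_n: x(t\rs n)\in H_n\}.
\]

\begin{lemma}
\label{signed}
For every $t\in2^\NN$, the element $[R_t]$ carries a $t$-signature.
\end{lemma}

\begin{proof}
For $i\in a_t$ and $u<F_i$, let $R_t(i,u)$ consist of those $x\in R_t\cap\Omega_n$, with $h(n)>i$, for which the $i$-th entry of $x(t\rs n)$ belongs to $G_{i,u}$. Any $w_i+1$ of the sets $G_{i,u}$ cover $K_i$, so the corresponding sets $R_t(i,u)$ cover all but finitely many points of $R_t$. This gives (S1).

For (S2), fix $u_i<F_i$ ($i\in a_t$) and let
\[
  C_j=\bigcup\{R_t(i,u_i): i\in a_t,\ i\ge j\}.
\]
By Lemma~\ref{infima}, it is enough to show that when $2^j\ge r$, the set $C_j$ is $r$-small via the point mass $\delta_t$.

Suppose that $(\vec s,P,W)$ is a $(\delta_t,r)$-probe in $C_j$ at a level $n>r$. If $t\rs n$ did not occur in $\vec s$, then for $p\in P$ we would have
\[
  \mu_{\vec s,p}(W)\le|H_n|/|L_n|\le1/n<1/r .
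\]
So $t\rs n=s_l$ for some $l$. Since $\emptyset\ne W\subseteq Z(t)$, we have $\delta_t(E(s_l,W))=1$. If $i\in a_t$ and $j\le i<h(n)$, then $\sigma_i\subseteq s_l$, and every successor set at position $(l,i)$ has norm greater than $1/r\ge2^{-i}$. Such a set is not contained in $G_{i,u_i}$. Starting at the root, we can therefore build $p\in P$ whose entry at each of these positions $(l,i)$ lies outside $G_{i,u_i}$. Then $\mu_{\vec s,p}(C_j\cap\Omega_n)=0$, contrary to (P2).
\end{proof}

It remains to find a name $t$ for a given $X\notin\I$ such that $R_t\notin\I$. A particular name may fail, since $X$ may avoid the points $x$ with $x(t\rs n)\in H_n$. We get around this by choosing the odd digits of $t$ at random. The following estimate shows that few strings need to be avoided.

\begin{lemma}
\label{few-bad}
Let $(\vec s,P,W)$ satisfy \textup{(P1)} and \textup{(P2)} at level $n$. Then all but at most $r+4r^2n^{r+2}$ strings $s\in\{0,1\}^n$ do not occur in $\vec s$ and satisfy
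\[
  \mu_{\vec s\cat s,\,p\cat v}(W)\ge\frac1{2r}\qquad\text{for all }p\in P\text{ and }v\in H_n .
\]
\end{lemma}

\begin{proof}
Fix $p\in P$ and write $\mu=\mu_{\vec s,p}$. Under $\mu$, the coordinates $x(s)$ with $s$ not in $\vec s$ are independent and uniform on $L_n$. For such $s$, let $f_s$ be the conditional expectation of $1_W-\mu(W)$ given $x(s)$. This is the orthogonal projection of $1_W$ onto the space of mean-zero functions of $x(s)$ in $L^2(\mu)$. These spaces are pairwise orthogonal, so $\sum_s\|f_s\|_2^2\le1$.

If the inequality of the lemma fails for $p$, $s$ and some $v$, then $|f_s|>1/(2r)$ on a set of measure $n^{-2}$. So it fails for at most $4r^2n^2$ strings $s$. There are at most $n^r$ choices of $p$, and at most $r$ strings in $\vec s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.existence}]
Fix $r$ such that $X$ is not $r$-small. Let $T=\{t:Z(t)=X\}$, and let $\nu$ be the probability measure on $T$ which makes the odd digits independent and uniform. We have $R_t\subseteq X$ for $t\in T$, so by Lemma~\ref{signed} it suffices to find $t\in T$ with $R_t\notin\I$.

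Suppose there is none. The map $t\mapsto R_t$ is continuous, so the set of pairs $(t,\lambda)\in T\times\Prob$ such that $R_t$ is $2r^2$-small via $\lambda$ is Borel. By Fact~\ref{fact.JvN} there is a $\nu$-measurable map $t\mapsto\lambda_t$ such that each $R_t$ is $2r^2$-small via $\lambda_t$. Let
\[
  \lambda=\int_T\lambda_t\,d\nu(t)\in\Prob .
\]
There are $(\lambda,r)$-probes in $X$ at infinitely many levels. Consider one such probe $(\vec s,P,W)$, at level $n$, and write $E_l=E(s_l,W)$ for $1\le l\le k$. By Markov's inequality and the bound $k\le r$, the set of $t$ satisfying
\begin{equation}
\label{eq.markov}
  \lambda_t(E_l)\le2r\,\lambda(E_l)\qquad(1\le l\le k)
\end{equation}
has $\nu$-measure at least $1/2$. Under $\nu$, the string $t\rs n$ is uniformly distributed over $2^{\lfloor n/2\rfloor}$ values. So if $n$ is large enough in terms of $r$, there is a set $T_n\subseteq T$ with $\nu(T_n)\ge1/4$ on which~\eqref{eq.markov} holds and $s=t\rs n$ satisfies the conclusion of Lemma~\ref{few-bad}.

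We check that for $t\in T_n$ the triple
\[
  \bigl(\vec s\cat(t\rs n),\ P\times H_n,\ W\cap R_t\bigr)
\]
is a $(\lambda_t,2r^2)$-probe. Condition (P1) holds because $k+1\le2r^2$. Since $W\subseteq X=Z(t)$, every $x\in W$ with $x(t\rs n)\in H_n$ belongs to $R_t$; so (P2) follows from Lemma~\ref{few-bad}. For $l\le k$, the successor sets at position $(l,i)$ are those of $P$. When $\sigma_i\subseteq s_l$, their norms exceed
\[
  \frac{\lambda(E_l)}{r}\ge\frac{\lambda_t(E_l)}{2r^2}\ge\frac{\lambda_t(E(s_l,W\cap R_t))}{2r^2}.
\]
The successor sets at position $(k+1,i)$ are equal to $K_i$, whose norm exceeds $1$. This gives (P3).

We have infinitely many sets $T_n$ of measure at least $1/4$, so some $t$ belongs to infinitely many of them. For this $t$, the set $R_t$ is not $2r^2$-small via $\lambda_t$, a contradiction.
\end{proof}

\section{Location of signatures}
\label{sec:location}

We turn to Theorem~\ref{main.location}. Its finite core is the next lemma, which says that the norms $\rho_j$ with $j\ne i$ cannot imitate $\rho_i$. Those with $j<i$ live on sets which are too small, while those with $j>i$ hardly notice a partition into $2^{F_i}$ pieces.

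\begin{lemma}
\label{pruning}
Let $P\subseteq H_n^k$ be a tree and let $i<h(n)$. Suppose that each $p\in P$ is labeled by a set $D(p)\subseteq F_i$ with at most $m$ elements. Then there are a set $D\subseteq F_i$ with $|D|\le mM_i^k$ and a pruning $P'$ of $P$ such that
\begin{enumerate}
  \item $D(p)\subseteq D$ for all $p\in P'$;
  \item each successor set at a position $(l,j)$ with $j\ne i$ keeps at least half of its norm;
  \item each successor set at a position $(l,i)$ keeps at least the fraction $2^{-F_i}$ of its norm.
\end{enumerate}
\end{lemma}

\begin{proof}
We extend the labeling to all nodes, working towards the root. Let $\eta$ be a node whose successors, at position $(l,j)$, have been labeled. If $j<i$, keep all of the successors, and label $\eta$ by the union of their labels. This multiplies the bound on the size of the labels by at most $|K_j|$.

If $j\ge i$, divide the successor set according to label, keep a class of largest norm, and give $\eta$ the label of that class. There are at most $2^{F_i}$ classes. For $j=i$ the required estimate follows from subadditivity. For $j>i$ it follows from Lemma~\ref{norms}, since $2^{F_i}\le Q_j$.

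Let $D$ be the label of the root. Then $|D|\le m\prod_{j<i}|K_j|^k=mM_i^k$. The label of a node contains the labels of the successors we kept, so $D(p)\subseteq D$ for $p\in P'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.location}]
Suppose that $b$ carries a $t$-signature and $b\not\le[Z(t)]$. Meeting each member of the signature with $b\sm[Z(t)]$ gives a $t$-signature on that element. So we may assume that $b=[Y]$, where
\[
  Y\notin\I\qquad\text{and}\qquad Y\cap Z(t)=\emptyset .
\]
Fix $r$ such that $Y$ is not $r$-small, and choose representatives $Y(i,u)\subseteq Y$ for the members of the signature. By (S1), for each $i\in a_t$ the points of $Y$ which lie outside more than $w_i$ of the sets $Y(i,u)$ form a member of $\I$. After adding these points to each $Y(i,u)$, we have
\begin{equation}
\label{eq.multiplicity}
  |\{u<F_i: x\notin Y(i,u)\}|\le w_i\qquad(x\in Y,\ i\in a_t).
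\end{equation}

\begin{claim}
\label{uniformly-small}
For every $r'$ and all but finitely many $i\in a_t$, each of the sets $Y(i,u)$, $u<F_i$, is $r'$-small.
\end{claim}

\begin{proof}
If not, choose $u_i$ ($i\in a_t$) so that $Y(i,u_i)$ fails to be $r'$-small for infinitely many $i$. Let $C_0\supseteq C_1\supseteq\cdots$ represent the sequence given by (S2). By Lemma~\ref{infima}, some $C_j$ is $4r'$-small. For $i\in a_t$ with $i\ge j$ we have $Y(i,u_i)\sm C_j\in\I$, so $Y(i,u_i)$ is $r'$-small by Lemma~\ref{unions}. This is a contradiction.
\end{proof}

By the claim, we can choose $i_1<i_2<\cdots$ in $a_t$ and measures $\lambda_{j,u}\in\Prob$ such that
\begin{equation}
\label{eq.small}
  Y(i_j,u)\text{ is $4^j$-small via }\lambda_{j,u}\qquad(j\ge1,\ u<F_{i_j}).
\end{equation}
Let
\[
  \lambda_j=\frac1{F_{i_j}}\sum_{u<F_{i_j}}\lambda_{j,u},\qquad\lambda=\sum_{j\ge1}2^{-j}\lambda_j .
\]
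Next we amplify $\lambda$ near $t$. The punctured neighborhoods $\{t'\ne t: t\rs m\subseteq t'\}$ decrease to the empty set, so among them we can find $V_1\supseteq V_2\supseteq\cdots$ with $\lambda(V_q)\le2^{-q}$. The measure $\frac12(\lambda+\sum_{q\ge1}\lambda\rs V_q)$ has total mass at most $1$, and so is dominated by some $\lambda'\in\Prob$. For Borel sets $E$ we then have
\begin{equation}
\label{eq.amplify}
  \lambda'(E)\ge\tfrac12\lambda(E),\qquad\text{and}\qquad\lambda'(E)\ge\tfrac q2\lambda(E)\ \text{ if }E\subseteq V_q .
\end{equation}

Since $Y$ is not $r$-small, there are an infinite set $N$ and, for each $n\in N$, a $(\lambda',r)$-probe $(\vec s^{\,n},P^n,W^n)$ in $Y$ at level $n$. Shrinking $N$, we may assume that every $\vec s^{\,n}$ has the same length $k\le r$, and that for each $l$ the strings $s^n_l$ converge to a point $t_l\in2^\NN$. If $t_l\ne t$ then $a_t\cap a_{t_l}$ is finite. So we can fix $j$ so large that, writing $i=i_j$,
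\begin{equation}
\label{eq.choice}
  2^j\ge8r^2,\qquad i\ge4r,\qquad\text{and}\qquad\sigma_i\not\subseteq t_l\ \text{ whenever }t_l\ne t .
\end{equation}

\begin{claim}
\label{survivor}
For all large enough $n\in N$, there is $u<F_i$ such that there is a $(\lambda_{j,u},4^j)$-probe in $Y(i,u)$ at level $n$.
\end{claim}

\begin{proof}
We drop the superscript $n$, and write $E_l=E(s_l,W)$ and $q=2^{F_i}$. Since $W\subseteq Y$ is disjoint from $Z(t)$, we have $t\notin E_l$ for every $l$. Hence if $t_l=t$, then $E_l\subseteq V_q$ for large $n$. If $t_l\ne t$, then $\sigma_i\not\subseteq s_l$ for large $n$. We may therefore assume that $h(n)>i$ and
\begin{equation}
\label{eq.near}
  \sigma_i\subseteq s_l\ \Longrightarrow\ E_l\subseteq V_q\qquad(1\le l\le k).
\end{equation}

For $p\in P$ let
\[
  D(p)=\Bigl\{u<F_i:\mu_{\vec s,p}\bigl(W\sm Y(i,u)\bigr)>\frac1{2r}\Bigr\}.
\]
By~\eqref{eq.multiplicity} we have $\sum_u\mu_{\vec s,p}(W\sm Y(i,u))\le w_i$, so $|D(p)|\le2rw_i$. Let $P'$ and $D$ be given by Lemma~\ref{pruning}. By~\eqref{eq.choice} and the definition of $F_i$,
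\[
  |D|\le2rw_iM_i^{\,r}<F_i/2 .
\]

Let $S$ be a successor set of $P'$ at a position $(l,i')$ with $\sigma_{i'}\subseteq s_l$. If $i'\ne i$, then $\rho_{i'}(S)>\lambda'(E_l)/(2r)$. If $i'=i$, then $\rho_{i'}(S)>\lambda'(E_l)/(qr)$, and $E_l\subseteq V_q$ by~\eqref{eq.near}. In both cases,~\eqref{eq.amplify} gives
\begin{equation}
\label{eq.norm}
  \rho_{i'}(S)>\frac{\lambda(E_l)}{4r}.
\end{equation}

For each $l$, Markov's inequality shows that at most $F_i/(2r)$ values of $u$ satisfy $\lambda_{j,u}(E_l)>2r\lambda_j(E_l)$. As $k\le r$ and $|D|<F_i/2$, there is $u\in F_i\sm D$ such that
\[
  \lambda_{j,u}(E_l)\le2r\,\lambda_j(E_l)\le2^{j+1}r\,\lambda(E_l)\qquad(1\le l\le k).
\]
Let $W'=W\cap Y(i,u)$. For $p\in P'$ we have $u\notin D(p)$, so
\[
  \mu_{\vec s,p}(W')\ge\frac1{2r}\ge4^{-j}.
\]
For $S$ as above,~\eqref{eq.norm} and~\eqref{eq.choice} give
\[
  \rho_{i'}(S)>\frac{\lambda_{j,u}(E_l)}{8r^2\,2^j}\ge\frac{\lambda_{j,u}(E(s_l,W'))}{4^j}.
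\]
Finally $k\le r\le4^j$. Thus $(\vec s,P',W')$ is a $(\lambda_{j,u},4^j)$-probe in $Y(i,u)$.
\end{proof}

There are only finitely many $u<F_i$, so one of them satisfies Claim~\ref{survivor} for infinitely many $n$. This contradicts~\eqref{eq.small}.
\end{proof}

\begin{rmk}
The sets $G_{i,u}$ have small norm, although every point of $K_i$ lies in nearly all of them. No measure behaves in this way, and the bound on $|D(p)|$ in the last proof exploits the difference. The construction therefore relies on pathological submeasures. We do not know whether Conjecture~\ref{conj.CH} holds for the nonpathological analytic P-ideals of~\cite{Farah.AQ}.
\end{rmk}

\end{document}
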